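# Character Sheaves on the Tate Curve and Depth-zero Characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an unramified group over a $p$-adic field $F$ with uniformizer $\varpi$, and let $\mathcal M$ be the variety of framed semistable $G$-bundles of degree zero on the Tate curve $\mathbb G_m/\varpi^{\mathbb Z}$. We attach to each point of the apartment an affinoid chart of $\mathcal M$ whose reduction is the reductive quotient of the corresponding parahoric subgroup. We prove that nearby cycles along these charts give an equivalence between tame character sheaves on $\mathcal M$ and equivariant coefficient systems of character sheaves, of finite holonomy, on the Bruhat–Tits building. We then show that the traces of Frobenius on these sheaves span exactly the space of depth-zero characters of $G(F)$ on the union of the parahoric subgroups. There is no restriction on $p$. As an example, for simply connected $G$, each endoscopic character of a DeBacker–Reeder packet comes from one irreducible perverse sheaf on $\mathcal M$.

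## Introduction

In a 2005 preprint [AC], Anne-Marie Aubert and Clifton Cunningham combined the coefficient systems of Schneider and Stuhler [SS] with Lusztig's character sheaves in order to study depth-zero supercuspidal characters. Their objects are infinite collections of sheaves, one for each facet of the building. They announced that such a collection should come from a single sheaf on a rigid analytic space, through vanishing cycles on affinoids attached to parahoric subgroups, but gave no construction. Cunningham and Salmasian [CuS] later took nearby cycles of character sheaves on $G$ itself and matched certain representations of $\mathrm{GL}(N)$.

In this article we construct such a theory for every unramified group. The space we use is not $G$ but the variety $\mathcal M$ of framed semistable $G$-bundles on the Tate curve $E=\mathbb G_m/\varpi^{\mathbb Z}$. It is smooth, of dimension $\dim G$, and of characteristic zero. Its character sheaves are ordinary algebraic perverse sheaves. We show that their nearby cycles are exactly the coefficient systems of finite holonomy, and that their Frobenius traces give the characters of all depth-zero representations, supercuspidal or not.

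The dual group suggests why $E$ appears. The geometric fundamental group of $E$ is $\hat{\mathbb Z}(1)\times\hat{\mathbb Z}$. Frobenius acts on the first factor as on tame inertia, and fixes the second. A tame Frobenius-equivariant $\hat G$-local system on $E$ is therefore a tame Langlands parameter together with an element of its centralizer. Such pairs are expected to index endoscopic characters.

The link between loop groups and bundles on elliptic curves goes back to Looijenga and to [BG]. Ben-Zvi and Nadler [BN] proposed sheaves on these moduli spaces as a substitute for character sheaves on loop groups. The closest earlier theorem is that of Li and Nadler [LN]. Over $\mathbb C$, they glue the category of sheaves with nilpotent singular support from the categories of character sheaves attached to the faces of an alcove. Our charts are non-archimedean versions of theirs. Their setting has no reduction modulo $p$ and no Frobenius, so it does not produce characters.

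A different approach works on the infinite-dimensional loop group. Lusztig [L5] conjectured formulas for unipotent characters in terms of affine Springer fibres. Bezrukavnikov and Varshavsky [BV] proved such formulas for parameters in general position, over $\mathbb F_q((t))$ with $p$ large. He, Heleodoro and Zhu [HHZ] define and classify tame character sheaves on loop groups.

$$*\ *\ *$$

The paper is arranged as follows.

Section 1 fixes notation and defines coefficient systems. Section 2 proves that nearby cycles identify tame character sheaves in characteristic zero with character sheaves in characteristic $p$, bad primes included (Theorem 2.2). That the nearby cycles are sums of character sheaves was shown, under hypotheses on the group, in [AcC].

Section 3 defines character sheaves on $\mathcal M$ by Lusztig's recipe for admissible complexes, using the stratification of Frățilă, Gunningham and Li [FGL]. It also classifies coefficient systems (Proposition 3.4). This classification parallels those of [Li] and [HHZ], and we include a short proof. Section 4 constructs the charts and proves the first main result, Theorem 4.4.

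Sections 5 and 6 bring in Frobenius and prove the second main result, Theorem 6.2. Section 7 treats examples. No result of [AC] is used, and Section 7.2 corrects one of the models given there.

The principal results are:

- Theorem 4.4, which identifies tame character sheaves on $\mathcal M$ with coefficient systems of finite holonomy;
- Theorem 6.2, which shows that their Frobenius traces and the depth-zero characters span the same space;
- Theorem 7.1, which realizes endoscopic characters by single irreducible sheaves.

We do not treat positive depth, nor elements outside the parahoric subgroups.

## 1. Basic notions

### 1.1. Fields and groups

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$ and uniformizer $\varpi$. Let $C$ be a completed algebraic closure, with ring of integers $\mathfrak o_C$ and residue field $k$. Let $\breve F\subset C$ be the completed maximal unramified extension, with ring of integers $\mathfrak o$.

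Fix compatible roots $\varpi^{1/n}\in C$. They generate a totally ramified extension, so geometric Frobenius has a lift $\sigma$ to $C$ that fixes them all. Sheaves and representations have coefficients in $\bar{\mathbb Q}_\ell\cong\mathbb C$, with $\ell\neq p$.

Let $G$ be a connected reductive group over the integers of $F$. Let $T$ be a maximal torus in a Borel subgroup, with normalizer $N$, cocharacter lattice $\Lambda$ and Weyl group $W$ over $\mathfrak o$. Put $V=\Lambda\otimes\mathbb Q$. Each $x\in V$ gives an element $\varpi^x\in T(C)$. For a reductive subgroup $M\supset T$ put $N_M=(N\cap M)(\mathfrak o)$.

An *action* of a group on a sheaf means a lift of its action on the underlying space. A perverse sheaf that is equivariant for a connected group has a *canonical action* of that group, and all morphisms respect it.

### 1.2. Reductive quotients and their lifts

We regard $V$ as the set of rational points of the enlarged apartment of $T$ over $\breve F$. Its walls are given by $\alpha(x)=m$, with $\alpha$ a root and $m\in\mathbb Z$. Write $x\le y$ if $x$ lies in the closure of the facet of $y$.

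Let $G_x\subset G_{\mathfrak o}$ be the connected reductive subgroup containing $T$ whose roots are those with $\alpha(x)\in\mathbb Z$. The map $\iota_x(g)=\varpi^{-x}g\varpi^x$ embeds $G_x(\mathfrak o)$ in the parahoric subgroup $G(\breve F)_x$. It identifies $\bar G_x=G_{x,k}$ with the reductive quotient. If $x\le y$, then $G_y$ is a Levi component of the parabolic subgroup of $G_x$ defined by $\alpha(y-x)\ge0$.

A *flat* is a non-empty intersection of walls, $V$ included. For a flat $\mathfrak a$ put $G_{\mathfrak a}=G_y$, with $y$ generic in $\mathfrak a$. Let $\Lambda_{\mathfrak a}\subset\Lambda$ be the lattice of translations preserving $\mathfrak a$. The map $\mathfrak a\mapsto G_{\mathfrak a}$ is a bijection from flats through $x$ to Levi subgroups of $G_x$ containing $T$.

Put $\Gamma=N(\breve F)$. An element $\gamma=\varpi^{-\lambda}n$, with $\lambda\in\Lambda$ and $n\in N(\mathfrak o)$, acts on $V$ by $x\mapsto nx+\lambda$. It maps $G_x$ to $G_{\gamma x}$ by conjugation by $n$. Put $\Gamma_x=\iota_x(N_{G_x})$, and $\Gamma_{\mathfrak a}=\iota_x(N_{G_{\mathfrak a}})$ for any $x\in\mathfrak a$.

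### 1.3. Character sheaves

For a connected reductive group $M$ over $C$ or $k$, let $\mathrm{Ch}(M)$ be the category of finite direct sums of character sheaves. We recall the definition [L2, §2].

For a sequence $\mathbf s=(s_1,\dots,s_r)$ of simple reflections, let $\bar Y_{\mathbf s}$ be the variety of tuples $(g,B_0,\dots,B_r)$. Here $g\in M$, the Borel subgroups $B_{i-1}$ and $B_i$ are equal or in position $s_i$, and $B_r=gB_0g^{-1}$. This variety is smooth and is proper over $M$. The divisors $B_{i-1}=B_i$ have normal crossings.

A Kummer local system $\mathcal L$ on $T$ fixed by $s_1\cdots s_r$ gives a rank one local system on the complement of some of these divisors. Let $\bar{\mathcal L}$ be its extension by zero. The direct image $\bar K^{\mathcal L}_{\mathbf s}$ of $\bar{\mathcal L}$ on $M$ is semisimple, and its dual is a shift of $\bar K_{\mathbf s}^{\mathcal L^{-1}}$. The character sheaves are the simple perverse sheaves occurring, up to shift, in these complexes.

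We use the following results of Lusztig. Parabolic restriction is normalized by the Tate twist by the dimension of the unipotent radical.

- **(L1)** Character sheaves are equivariant, and their supports are stable under $Z(M)^0$ [L2, 2.18].
- **(L2)** Parabolic restriction takes $\mathrm{Ch}(M)$ to $\mathrm{Ch}(L)$ [L2, 6.9].
- **(L3)** Over $C$, the character sheaves are the admissible complexes of [L1]; see [L2, 23.1].
- **(L4)** Over $k$, for any $\mathbb F_q$-structure, the characteristic functions of the Frobenius-stable character sheaves form an orthogonal basis of the class functions on $M(\mathbb F_q)$. This is [L2, 25.2], valid for all $p$ by [L4].

### 1.4. Parabolic restriction

Let $P=LU$ be a parabolic subgroup of $M$. Let $L'\subset L$ be the open set on which $1-\mathrm{Ad}(l)$ is invertible on $\mathrm{Lie}\,M/\mathrm{Lie}\,L$. The conjugation map $M\times L'\to M$ is smooth.

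**Lemma 1.1.** *For $A\in\mathrm{Ch}(M)$, the sheaf $\mathrm{res}_PA$ is canonically the intermediate extension of $A|_{L'}[\dim L-\dim M]$.*

*Proof.* Conjugation is an isomorphism $U\times L'\to L'U$, so equivariance gives the assertion over $L'$. Every coset of $Z(L)^0$ meets $L'$. By (L1) and (L2), $\mathrm{res}_PA$ is semisimple with no summand supported outside $L'$. ∎

We therefore write $\mathrm{res}_L$. On the open sets $L'$, the transitivity isomorphisms for parabolic restriction become those for ordinary restriction. A character sheaf is *cuspidal* if all its proper restrictions vanish.

### 1.5. Coefficient systems

**Definition 1.2.** Let $R$ be $C$ or $k$. A *coefficient system over $R$* consists of:

- objects $A_x\in\mathrm{Ch}(G_{x,R})$ for $x\in V$;
- transitive isomorphisms $\mathrm{res}_{G_y}A_x\to A_y$ for $x\le y$;
- an action of $\Gamma$ on these data, such that $\Gamma_x$ acts canonically on $A_x$.

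Their category is denoted $\mathcal C_R$.

Any facet of the building of $G(\breve F)$ can be moved into the apartment together with its faces. An element that carries $y\in V$ into $V$ lies in $\Gamma\,G(\breve F)_y$. Hence an object of $\mathcal C_k$ extends uniquely to a $G(\breve F)$-equivariant system on the whole building. These are the weakly-equivariant coefficient systems of [AC] whose terms are sums of character sheaves.

## 2. Reduction of character sheaves

In this section $M$ is a split reductive group over $\mathfrak o$, with Borel subgroup $B\supset T$.

Let $\Psi$ denote nearby cycles from $C$ to $k$. This functor is perverse exact. It commutes with duality, external products, smooth pull-back and proper direct image; see [I, §4] and [HS].

### 2.1. A decomposition into cells

Call an $\mathfrak o$-scheme a *cell* if it is isomorphic to some $\mathbb G_m^a\times\mathbb A^b$. A cell is affine and has trivial Picard group. Torsors over it under split connected solvable groups are therefore trivial.

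**Lemma 2.1.** *The scheme $\bar Y_{\mathbf s}\times_M\bar Y_{\mathbf s'}$ has a finite filtration by closed subschemes whose successive differences are cells.*

*Proof.* A point consists of $g$ and two galleries $(B_i)$ and $(B_j')$. First stratify by the set of repetitions in each gallery, the Bruhat cell of $B_0$, and the relative position $v$ of $(B_0,B_0')$.

On a stratum, the pairs $(B_0,B_0')$ form an affine space, over which they can be conjugated to $(B,{}^vB)$. The stratum is thus the product of an affine space with a $(B\cap{}^vB)$-torsor over a scheme $Q$. Here $Q$ classifies galleries without repetition, of a fixed type, from ${}^vB$ to $B$. Such a gallery follows $(B_j')$, then the minimal gallery from ${}^{gv}B$ to ${}^gB$, then $(B_i)$ backwards.

Now stratify $Q$ by the Bruhat cells of all its terms, as in Deodhar's decomposition. Suppose one term lies in the cell of $w$ and the next step has type $s$.

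- If $ws>w$, the next term ranges over an affine line in the cell of $ws$.
- If $ws<w$, the next term is either one determined point in the cell of $ws$, or ranges over a copy of $\mathbb G_m$ in the cell of $w$.

The condition of ending at $B$ only prescribes the last Bruhat cell. So each stratum is an iterated $\mathbb A^1$- or $\mathbb G_m$-bundle, and is a cell. ∎

### 2.2. The reduction theorem

Call a character sheaf on $M_C$ *tame* if it occurs in some $\bar K_{\mathbf s}^{\mathcal L}$ with $\mathcal L$ of order prime to $p$.

**Theorem 2.2.** *The functor $\Psi$ gives a bijection from tame character sheaves on $M_C$ to character sheaves on $M_k$, and kills all other character sheaves. On $\mathrm{Ch}(M_C)$ it commutes with parabolic restriction, compatibly with transitivity.*

*Proof.* Let $\mathcal L$ have order prime to $p$. Then $\bar{\mathcal L}$ and $K=\bar K_{\mathbf s}^{\mathcal L}$ are defined over $\mathfrak o$. The sheaf $\bar{\mathcal L}$ is tamely ramified along a relative normal crossings divisor, so it has no vanishing cycles [SGA7, XIII, 2.1.11]. By properness, $\Psi K_C=K_k$. Hence $\Psi$ sends tame character sheaves into $\mathrm{Ch}(M_k)$, and every character sheaf on $M_k$ is a summand of such an image.

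Let $K'=\bar K_{\mathbf s'}^{\mathcal L'}$ be a second complex of this kind. Consider the natural map
$$R\Gamma_c(M_k,\Psi K_C\otimes\Psi K'_C)\longrightarrow R\Gamma_c(M_C,K_C\otimes K'_C).\tag{2.1}$$
It is the specialization map for the cohomology of $\bar{\mathcal L}\boxtimes\bar{\mathcal L}'$ on $\bar Y_{\mathbf s}\times_M\bar Y_{\mathbf s'}$.

On each cell of Lemma 2.1, this sheaf is either zero or of rank one and order prime to $p$. In the second case Kummer theory shows that it is the pull-back of a Kummer system on $\mathbb G_m^a$. Its cohomology with compact supports is then constant over $\mathfrak o$. So (2.1) is an isomorphism.

This property passes to direct summands. For perverse sheaves, $\mathrm{Hom}(A,A')$ is dual to $H^0_c(A\otimes\mathbb DA')$. Therefore
$$\dim\mathrm{Hom}(\Psi A,\Psi A')=\dim\mathrm{Hom}(A,A')$$
for all tame character sheaves $A$ and $A'$. The semisimple objects $\Psi A$ are thus simple and pairwise distinct. This proves the bijection.

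Now let $\mathcal L$ have order $n=p^am$, with $a>0$ and $p\nmid m$. The power map $[n]$ of $T$ is finite over $\mathfrak o$, so $\Psi([n]_*\bar{\mathbb Q}_\ell)$ is the sheaf $[n]_*\bar{\mathbb Q}_\ell$ on $T_k$. This has rank $m^{\dim T}$, which the summands of order dividing $m$ already account for. Hence $\Psi\mathcal L=0$.

Locally over the variety of galleries, $\bar Y_{\mathbf s}$ is a product with $B$, and $\bar{\mathcal L}$ is an external product with a $W$-conjugate of $\mathcal L$. So $\Psi\bar{\mathcal L}=0$, and hence $\Psi\bar K^{\mathcal L}_{\mathbf s}=0$.

Finally, smooth base change along $M\times L'\to M$ identifies $\mathrm{res}_L\Psi A$ with $\Psi\,\mathrm{res}_LA$ over $L'_k$. Both lie in $\mathrm{Ch}(L_k)$, so the identification extends uniquely to $L_k$. Transitivity may be checked on the open sets $L'$. ∎

## 3. Cuspidal families

### 3.1. Bundles and strata

Let $E$ be the Tate curve, so that $E^{an}=\mathbb G_m^{an}/\varpi^{\mathbb Z}$. Let $\mathcal M$ be the moduli space over $C$ of semistable $G$-bundles of degree zero on $E$, framed at the origin. It is a smooth $G$-variety of dimension $\dim G$ [FGL]. Since $G$ and $E$ are defined over $F$, the automorphism $\sigma$ acts on it.

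An analytic map $a:\mathbb G_m\to G$ defines the bundle with *multiplier* $a$. Its sections satisfy $f(\varpi z)=a(z)f(z)$, and it is framed by evaluation at $z=1$. Constant multipliers identify the variety $T_E=\Lambda\otimes E$ of framed $T$-bundles with $T^{an}/\varpi^\Lambda$.

For a reductive subgroup $H$, constant unipotent multipliers identify the unipotent variety of $H$ with the variety of framed unipotent $H$-bundles. Indeed, these bundles are induced from Atiyah's $\mathbb G_a$-bundle, so the map is algebraic. It is bijective by Atiyah's classification, and its target is normal by [FGL, §1.1].

We treat two cases together:

- $X=M_C$ is a reductive group containing $T$, and $T_X=T$;
- $X=\mathcal M$, $M=G$, and $T_X=T_E$.

A *datum* for $X$ is a triple $d=(H,Z,\mathcal O)$ of the following kind. The group $H$ is connected reductive, with $T\subset H\subset M$, and $\mathcal O$ is a unipotent class of $H$. The variety $Z$ is a component of the common kernel in $T_X$ of the roots of $H$. We require that no other root of $M$ be trivial on all of $Z$.

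Let $Z^{reg}\subset Z$ be the open set where no other root is trivial. Let $N_M(d)$ be the stabilizer of $d$ in $M$; it contains $H$ with finite index. Multiplication, meaning for bundles the twist by a central bundle, gives locally closed embeddings
$$Y_d=M\times^{N_M(d)}(Z^{reg}\times\mathcal O)\hookrightarrow X.$$
As $d$ runs over the $N_M$-orbits of data, the $Y_d$ partition $X$. For groups this is Lusztig's stratification [L1, §3]. For $\mathcal M$ it is the main theorem of [FGL, §1.1].

**Definition 3.1.** A *family* on $X$ assigns to each datum $d$ a local system $\mathcal E_d$ on $Z\times\mathcal O$. This is required to be a direct sum of products $\mathcal L\boxtimes\mathcal F$, where $\mathcal L$ has rank one and finite order, and $\mathcal F$ is a cuspidal $H$-equivariant local system in the sense of [L1]. A family also carries an action of $N_M$, such that $N_H$ acts canonically on $\mathcal E_d$.

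Each $\mathcal E_d$ descends to $Y_d$. Let $\mathrm{IC}(\mathcal E)$ be the sum of the resulting intersection complexes, one for each orbit of data. We define $\mathrm{Ch}(\mathcal M)$ to be the category of perverse sheaves $\mathrm{IC}(\mathcal E)$ on $\mathcal M$. Its simple objects are the *character sheaves on $\mathcal M$*.

The functor $\mathrm{IC}$ is fully faithful, because $Z^{reg}$ is dense in the smooth variety $Z$. Its values are semisimple.

**Lemma 3.2.** *For $X=M_C$, the functor $\mathrm{IC}$ is an equivalence from families to $\mathrm{Ch}(M_C)$. For a Levi subgroup $L\supset T$, the functor $\mathrm{res}_L$ corresponds to keeping only the data with $H\subset L$.*

*Proof.* Given $d$, let $L_d$ be the centralizer of $Z(H)^0$ in $M$, and let $\Sigma$ be the union of the $L_d$-conjugates of $Z\mathcal O$. The pairs $(L_d,\Sigma)$ are, up to conjugacy, the isolated pairs of [L1].

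By [L1, 2.10] and [L2, 7.11], an irreducible equivariant local system on $\Sigma$ is cuspidal exactly when its restriction to $Z\times\mathcal O$ has the form required in Definition 3.1. The admissible complexes are the intersection complexes of those irreducible local systems on $Y_d$ whose pull-back to the regular part of $\Sigma$ contains such a system. That pull-back is then a sum of conjugates of it. So the first assertion is (L3).

Every coset of $Z(L)^0$ meets $L'$, so the data for $L$ are the data for $M$ with $H\subset L$. Pull-back along the smooth map $M\times L'\to M$ preserves intersection complexes. The second assertion now follows from Lemma 1.1. ∎

### 3.2. Cuspidal components

Call a datum for a group $L$ *isolated* if $Z(H)^0=Z(L)^0$. By Lemma 3.2, the cuspidal character sheaves on $L_C$ are those attached to isolated data.

**Proposition 3.3.** *Let $R$ be $C$ or $k$. For $A\in\mathrm{Ch}(M_R)$ and a Levi subgroup $L\supset T$, let $A_L$ be the cuspidal part of $\mathrm{res}_LA$. Then $A\mapsto(A_L)$ is an equivalence from $\mathrm{Ch}(M_R)$ to the following category: collections of sums of cuspidal character sheaves $A_L$, with an action of $N_M$ in which $N_L$ acts canonically on $A_L$.*

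*Proof.* Each datum for $M$ is isolated in exactly one Levi subgroup. So over $C$ the statement is Lemma 3.2.

Let $A$ be simple over $C$. The simple summands of the $A_L$ are all conjugate, so either all are tame or none is. If $\Psi A=0$, then every $\Psi A_L$ vanishes. If $\Psi A\ne0$, then $\Psi A_L\ne0$ for any $L$ that is minimal with $\mathrm{res}_L\Psi A\neq0$. So the equivalence preserves tameness in both directions. Theorem 2.2 now gives the statement over $k$. ∎

### 3.3. Holonomy

**Proposition 3.4.** *The category $\mathcal C_R$ is equivalent to the category of collections $(A_{\mathfrak a})$ indexed by flats, where $A_{\mathfrak a}$ is a finite sum of cuspidal character sheaves on $G_{\mathfrak a,R}$, with an action of $\Gamma$ in which $\Gamma_{\mathfrak a}$ acts canonically on $A_{\mathfrak a}$.*

*Proof.* Let $A$ be a coefficient system. For $x\in\mathfrak a$, let $A_{\mathfrak a,x}$ be the cuspidal part of $\mathrm{res}_{G_{\mathfrak a}}A_x$. For $x\le y$ in $\mathfrak a$ we obtain transitive isomorphisms $A_{\mathfrak a,x}\to A_{\mathfrak a,y}$. The poset of facets in $\mathfrak a$ is contractible, so these objects are canonically identified with a single object $A_{\mathfrak a}$. The action of $\Gamma$ is inherited.

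Conversely, the $A_{\mathfrak a}$ with $x\in\mathfrak a$, together with the action of $\Gamma_x$, determine $A_x$ by Proposition 3.3. Passing from $x$ to $y\ge x$ forgets the flats that do not contain $y$, and this is parabolic restriction. The two constructions are mutually inverse. ∎

For $\lambda\in\Lambda_{\mathfrak a}$, the element $\varpi^{-\lambda}$ preserves $\mathfrak a$ and acts trivially on $G_{\mathfrak a}$. It therefore acts by an automorphism of $A_{\mathfrak a}$.

**Definition 3.5.** This action of $\Lambda_{\mathfrak a}$ is the *holonomy* of $A$ along $\mathfrak a$. Let $\mathcal C_R^{fin}$ be the category of systems all of whose holonomies have finite image.

## 4. Nearby cycles on the moduli of bundles

### 4.1. Uniformization of strata

Let $Z_0\subset T$ be a coset of a subtorus $S$, let $x\in V$, and let $Z$ be the image of $\varpi^xZ_0$ in $T_E$. Since $E[n]=\mu_n\times\langle\varpi^{1/n}\rangle$, we have
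$$\pi_1(Z)=\pi_1(Z_0)\times(X_*(S)\otimes\hat{\mathbb Z}).$$
So a local system of finite monodromy on $Z$ is the same as one on $Z_0$ together with an action of $X_*(S)$ through a finite quotient. Multiplication by $n$ on $E$ is covered by the $n$-th power map of $\mathbb G_m$. Hence the system on $Z_0$ is, after analytification, the pull-back along $t\mapsto\varpi^xt$. This determines it, by [Lü].

For $v\in X_*(S)\otimes\mathbb Q$, translation by $\varpi^v$ lifts to the $n$-th power covering as translation by $\varpi^{v/n}$. This identifies the pull-backs for $x$ and $x+v$. We call the identification *parallel transport*. For integral $v$ it gives the action of $X_*(S)$ above.

**Proposition 4.1.** *There is a canonical equivalence $A\mapsto(A^x)_{x\in V}$ from $\mathrm{Ch}(\mathcal M)$ to $\mathcal C_C^{fin}$. The family of $A^x$ is obtained from that of $A$ by pull-back along $t\mapsto\varpi^xt$, and the transition maps are given by parallel transport.*

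*Proof.* Let $(H,Z,\mathcal O)$ be a datum for $\mathcal M$, and put $S=Z(H)^0$. The preimage of $Z$ in $T(C)$ is a $\varpi^\Lambda$-orbit of cosets $\tilde Z$ of $S$. Each coset has stabilizer $\varpi^{X_*(S)}$.

On $\tilde Z$, every root of $H$ has a constant value in $\varpi^{\mathbb Z}$. So the valuations of the points of $\tilde Z$ form a flat $\mathfrak a$ with $\Lambda_{\mathfrak a}=X_*(S)$. Moreover $\tilde Z=\varpi^xZ_0$ for all $x\in\mathfrak a$, where $Z_0$ is a component of $Z(H)$.

For $t\in T(\mathfrak o_C)$, comparing absolute values gives
$$\alpha(\varpi^xt)\in\varpi^{\mathbb Z}\iff\alpha(x)\in\mathbb Z\ \text{ and }\ \alpha(t)=1.\tag{4.1}$$
Thus the triples $(H,\tilde Z,\mathcal O)$ correspond bijectively to pairs consisting of a flat $\mathfrak a$ and an isolated datum $(H,Z_0,\mathcal O)$ for $G_{\mathfrak a}$. This bijection is $\Gamma$-equivariant, if $\varpi^{-\lambda}n$ acts on $T$ by $t\mapsto\varpi^\lambda ntn^{-1}$.

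Now $\Gamma/\varpi^\Lambda=N(\mathfrak o)$. By the discussion before the proposition, families on $\mathcal M$ are therefore the same as $\Gamma$-equivariant collections of families on the isolated data of the groups $G_{\mathfrak a}$, with each $\Lambda_{\mathfrak a}$ acting through a finite quotient. Lemma 3.2 and Proposition 3.4 identify these collections with $\mathcal C_C^{fin}$. ∎

### 4.2. Affinoid charts

Let $\mathfrak G_x$ be the generic fibre of the formal completion of $G_x$ over $\mathfrak o_C$. It is an affinoid group with set of points $G_x(\mathfrak o_C)$ and reduction $\bar G_x$.

For $g\in G_x$, the expression $z^xgz^{-x}$ is a Laurent polynomial in $z$, because the roots of $G_x$ are integral on $x$. Let $c_x(g)$ be the framed bundle with multiplier
$$a(z)=\varpi^x\cdot z^xgz^{-x}.$$

**Lemma 4.2.** *This defines a morphism $c_x:\mathfrak G_x\to\mathcal M^{an}$, compatible with conjugation by $G_x$. If $(H,Z_0,\mathcal O)$ is a datum for $G_x$, $t\in Z_0$ and $u\in\mathcal O$, then $c_x(tu)$ is the product of the class of $\varpi^xt$ with the unipotent bundle $u$. The map $G^{an}\times\mathfrak G_x\to\mathcal M^{an}$ given by $(h,g)\mapsto h\cdot c_x(g)$ is smooth.*

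*Proof.* Choose $n$ with $nx\in\Lambda$, and put $z=y^n$. Then $E^{an}$ is the quotient of the $y$-torus by $\mu_n\times\mathbb Z$, acting by $y\mapsto\zeta\varpi^{m/n}y$. The substitution $f=y^{nx}f'$ turns $c_x(g)$ into the flat bundle with monodromy
$$(\zeta,m)\mapsto(nx)(\zeta)^{-1}g^m,$$
framed at $y=1$.

The first factor is central in $G_x$. This gives the compatibility with conjugation and the formula for $c_x(tu)$. In particular each $c_x(g)$ is semistable of degree zero. By relative GAGA [Kö], the family of these bundles defines a morphism to $\mathcal M^{an}$.

For smoothness we must show that $\mathrm{Lie}\,G_x$ maps onto $H^1(E,\mathrm{ad}\,c_x(g))$. The $y$-torus is quasi-Stein. So this group is the cokernel of
$$f(y)\mapsto f(\varpi^{1/n}y)-\mathrm{Ad}(g)f(y)$$
on the space of $\mu_n$-equivariant analytic maps $f=\sum f_my^m$ with values in $\mathrm{Lie}\,G$.

On $f_m$ the operator is $\varpi^{m/n}-\mathrm{Ad}(g)$. As $\mathrm{Ad}(g)$ is an isometry, for $m\neq0$ this operator has an inverse of norm at most one. Only $f_0$ contributes to the cokernel, and $f_0$ ranges over $\mathrm{Lie}\,G_x$. ∎

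We use Zariski-constructible perverse sheaves on rigid spaces [BH, §4]. Intersection complexes there are characterized by the usual conditions on the supports of a complex and of its dual. They are therefore preserved by analytification and, up to shift, by smooth pull-back.

**Proposition 4.3.** *For $A\in\mathrm{Ch}(\mathcal M)$ there is a canonical isomorphism*
$$c_x^*A^{an}[\dim G_x-\dim G]\cong(A^x)^{an}|_{\mathfrak G_x}.$$

*Proof.* We may suppose that $A$ is attached to one stratum $Y_d$. By Lemma 4.2 and $G$-equivariance, the left side is the intersection complex of the pull-back of $\mathcal E_d$ to $c_x^{-1}(Y_d)$.

The semisimple part of any $g\in G_x(\mathfrak o_C)$ is conjugate in $G_x(C)$ to some $t\in T(\mathfrak o_C)$. By (4.1), the roots of $G_x$ that are trivial on $t$ are the roots of $G$ that are trivial on the class of $\varpi^xt$. Hence $c_x^{-1}(Y_d)$ is the disjoint union of the spaces $Y_{d'}^{an}\cap\mathfrak G_x$, where $d'=(H,Z_0,\mathcal O)$ runs over the orbits of data for $G_x$ whose image is conjugate to $d$.

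All these spaces have codimension $\dim H-\dim Z_0-\dim\mathcal O$, as does $Y_d$. So they are open and closed in the smooth space $c_x^{-1}(Y_d)$.

By Lemma 4.2, on each of them $c_x$ is induced by $(t,u)\mapsto(\varpi^xt,u)$. The pulled-back local system is therefore the one that defines $A^x$. This identification extends uniquely to the intersection complexes. ∎

### 4.3. The equivalence

Let $\mathrm{sp}:\mathfrak G_x\to\bar G_x$ be the specialization map. For $A\in\mathrm{Ch}(\mathcal M)$ put
$$\Psi_xA=R\,\mathrm{sp}_*\,c_x^*A^{an}[\dim G_x-\dim G].$$
Call a character sheaf on $\mathcal M$ *tame* if some $\Psi_xA$ is non-zero.

**Theorem 4.4.** *For $A\in\mathrm{Ch}(\mathcal M)$, the complexes $\Psi_xA$ are sums of character sheaves. With parallel transport they form a coefficient system $\mathbf\Psi A$. The functor $\mathbf\Psi$ commutes with $\sigma$, and it is an equivalence*
$$\{\text{finite sums of tame character sheaves on }\mathcal M\}\xrightarrow{\ \sim\ }\mathcal C_k^{fin}.$$

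*Proof.* Proposition 4.3 and the comparison between algebraic and analytic nearby cycles [Hu, 3.5.13] give $\Psi_xA=\Psi(A^x)$. So $\mathbf\Psi$ is the equivalence of Proposition 4.1, followed by $\Psi$ at each point.

By Theorem 2.2, this second step is a functor $\mathcal C_C\to\mathcal C_k$. In terms of Proposition 3.4 it sends $(A_{\mathfrak a})$ to $(\Psi A_{\mathfrak a})$. In a simple object, the simple summands of the $A_{\mathfrak a}$ are all $\Gamma$-conjugate, so all are tame or none is. Theorem 2.2 shows that objects of the second kind are killed. It also shows that $\Psi$ is an equivalence from systems with tame terms to $\mathcal C_k$, and this equivalence preserves holonomy.

Every construction depends only on $G$, $T$, $E$ and the roots $\varpi^{1/n}$. All of these are preserved by $\sigma$, so $\mathbf\Psi$ commutes with $\sigma$. ∎

## 5. The action of Frobenius

### 5.1. Characteristic functions

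Let $\mathcal F$ be the space of $G(F)$-invariant collections $f=(f_y)$ of the following kind. The index $y$ runs over the building of $G(F)$, and $f_y$ is a class function on $\bar G_y(\mathbb F_q)$. Whenever $y\le y'$, the function $f_{y'}$ is the Harish-Chandra restriction of $f_y$, that is, its average over the unipotent radical. The space $\mathcal F$ is finite-dimensional.

A *Weil structure* on $A\in\mathrm{Ch}(\mathcal M)$ is an action of $\sigma$ on $A$. It extends the action of $G(\breve F)$ on $\mathbf\Psi A$ to $G(\breve F)\rtimes\langle\sigma\rangle$. The characteristic functions of the terms of $\mathbf\Psi A$ at the $\sigma$-fixed points then form an element $\chi_A\in\mathcal F$.

**Theorem 5.1.** *The elements $\chi_A$, for character sheaves $A$ on $\mathcal M$ with Weil structure, span $\mathcal F$.*

### 5.2. Proof of Theorem 5.1

We use the following standard fact.

**Lemma 5.2.** *Let $\mathcal W\to\mathbb Z$ be a surjective homomorphism with fibres $\mathcal W^m$. Suppose that $\bar{\mathbb Q}_\ell^\times$ is central in $\mathcal W$ and of finite index in $\mathcal W^0$. Consider the irreducible representations of $\mathcal W^0$ that extend to $\mathcal W$ and in which each scalar $c$ acts by $c^{-1}$. Choose one extension of each. Their characters form a basis of the $\mathcal W^0$-invariant functions on $\mathcal W^1$ that are homogeneous of degree $-1$.*

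*Proof.* The twisted group algebra of $\mathcal W^0/\bar{\mathbb Q}_\ell^\times$ is a product of matrix algebras. An element of $\mathcal W^1$ permutes the factors, and the functions in question are the traces twisted by this automorphism. A twisted trace vanishes on each factor that is moved. On a fixed factor, the twisted traces form a line spanned by the character of an extension. ∎

*Step 1: stabilizers.* Let $e=(\mathfrak a,B)$ consist of a flat and a cuspidal character sheaf on $G_{\mathfrak a,k}$. Consider the pairs $(\gamma\sigma^m,\varphi)$, where $\gamma\in\Gamma$, the element $\gamma\sigma^m$ preserves $\mathfrak a$, and $\varphi$ lifts its action to $B$. Let $\mathcal W_e$ be the group of these pairs, modulo $\Gamma_{\mathfrak a}$ with its canonical action.

The group $\mathcal W_e$ is graded by $m$, and we only consider those $e$ with $\mathcal W_e^1\neq\emptyset$. The lattice $\Lambda_{\mathfrak a}$, with identity lifts, is a normal subgroup. The product $\Lambda_{\mathfrak a}\times\bar{\mathbb Q}_\ell^\times$ has finite index in $\mathcal W_e^0$.

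If $A$ has a Weil structure, then $\mathcal W_e$ acts on $\mathrm{Hom}(B,(\mathbf\Psi A)_{\mathfrak a})$, each scalar $c$ acting by $c^{-1}$. Conversely, take a finite-dimensional representation of $\mathcal W_e/n\Lambda_{\mathfrak a}$ with this central character that is irreducible on $\mathcal W_e^0$. By Proposition 3.4 and Theorem 4.4, it arises from a character sheaf with Weil structure that involves only the $\Gamma$-conjugates of $e$.

*Step 2: a transform.* Call $a=(\tau,\varphi)\in\mathcal W_e^1$ *neutral* if $\tau$ fixes a point $z\in\mathfrak a$ and $\tau=g^{-1}\sigma g$ for some $g\in G(\breve F)$.

For $f\in\mathcal F$, transport $f_{gz}$ by $g$ to a class function $f_{z,\tau}$ on $\bar G_z(k)^\tau$. By $G(F)$-invariance it does not depend on $g$. By (L4) we can write $f_{z,\tau}=\sum c_i\chi_{K_i}$, where the $K_i$ are character sheaves with an action of $\tau$. Put
$$\hat f(a)=\sum_ic_i\,\mathrm{tr}\bigl(a,\ \mathrm{Hom}(B,\mathrm{res}_{G_{\mathfrak a}}K_i)\bigr).\tag{5.1}$$

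The same formula holds for any such expression with $K_i\in\mathrm{Ch}(\bar G_z)$. Indeed, both sides depend only on the traces of $\tau$ on the multiplicity spaces of the $\tau$-stable simple summands.

By transitivity of restriction, (5.1) is then unchanged when $z$ is replaced by a $\tau$-fixed point $z'\ge z$ of $\mathfrak a$. The fixed points form an affine space, so $\hat f(a)$ does not depend on $z$.

Let $\eta\in\Gamma_z$. By Lang's theorem, $\eta\tau$ is conjugate to $\tau$ under $G(\breve F)_z$. Hence $f_{z,\eta\tau}=\sum c_i\chi_{K_i}$ with the same coefficients, where $\eta$ acts canonically on $K_i$. So (5.1) also computes $\hat f$ on elements lying over $\eta\tau$. In particular $\hat f$ is well defined modulo $\Gamma_{\mathfrak a}$.

The function $\hat f$ is homogeneous of degree $-1$ and invariant under conjugation by $\Gamma$. For $f=\chi_A$ it is the character of the representation in Step 1.

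*Step 3: the transform is injective.* Every point of the building of $G(F)$ is conjugate to a point in the facet of some $x\in V^\sigma$. For such $x$, expand $f_x$ in the basis (L4). All elements over $\Gamma_x\sigma$ that belong to flats through $x$ are neutral.

By Proposition 3.3, the $\sigma$-stable character sheaves on $\bar G_x$ with a given cuspidal component $e$ correspond to irreducible representations as in Lemma 5.2. The group there is the subgroup of $\mathcal W_e$ lying over $\Gamma_x\rtimes\langle\sigma\rangle$. Their characters are linearly independent on the elements of degree one. So $\hat f=0$ forces $f_x=0$.

Since $\mathcal F$ is finite-dimensional, there is a finite set $S$ of neutral elements such that $f\mapsto\hat f|_S$ is injective. After conjugating, we may assume that the pairs $e$ occurring in $S$ are pairwise non-conjugate.

*Step 4: interpolation.* Fix one such $e$. We claim that the following holds for all sufficiently divisible $n$. If $a,b\in S\cap\mathcal W_e$, if $c$ is a scalar, and if $ca$ and $b$ are $\mathcal W_e^0$-conjugate modulo $n\Lambda_{\mathfrak a}$, then they are $\mathcal W_e^0$-conjugate.

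Choose representatives $r$ for the finite group $\mathcal W_e^0/(\Lambda_{\mathfrak a}\times\bar{\mathbb Q}_\ell^\times)$. Suppose the conjugating element is $\delta r$, with $\delta\in\Lambda_{\mathfrak a}$. Then $c\,rar^{-1}=\delta'b$, where $\delta'\in\Lambda_{\mathfrak a}$ depends only on $(r,a,b)$, and
$$\delta'+(1-b)\delta\in n\Lambda_{\mathfrak a}.$$
Only finitely many $\delta'$ occur, and $\Lambda_{\mathfrak a}/(1-b)\Lambda_{\mathfrak a}$ is residually finite. For sufficiently divisible $n$, the displayed relation therefore forces $\delta'\in(1-b)\Lambda_{\mathfrak a}$. Then $\delta'b$ is conjugate to $b$, which proves the claim.

Given $f$, the claim shows that $\hat f$ on $S\cap\mathcal W_e$ extends to a homogeneous invariant function on $\mathcal W_e^1/n\Lambda_{\mathfrak a}$. By Lemma 5.2 and Step 1, this function is a combination of the characters attached to character sheaves that involve only conjugates of $e$. Summing over $e$ gives a combination $f'$ of the $\chi_A$ with $\hat f'=\hat f$ on $S$. Hence $f'=f$. ∎

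## 6. Depth-zero representations

### 6.1. Distributions associated to character sheaves

Let $G(F)_0$ be the union of the parahoric subgroups of $G(F)$. It is open and closed. For simply connected semisimple $G$ it is the set of all compact elements. An element of $G(F)_0$ that stabilizes a facet lies in the parahoric subgroup of that facet.

In this subsection we use the reduced building, fix a Haar measure, and inflate $f_y$ to $G(F)_y$. The cancellation in the next proof is of the kind used in [MS] and [BKV].

**Proposition 6.1.** *Let $f\in\mathcal F$ and $\psi\in C_c^\infty(G(F))$. The sum over facets*
$$D_f(\psi)=\sum_{i\subset\Sigma}(-1)^{\dim i}\int_{G(F)_i}\psi f_i$$
*is the same for all sufficiently large finite convex subcomplexes $\Sigma$. It defines an invariant distribution supported on $G(F)_0$. If $\psi$ is inflated from $\bar G_o(\mathbb F_q)$ for a point $o$, then $D_f(\psi)=\int\psi f_o$.*

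*Proof.* We may assume that $\psi$ is supported in one parahoric subgroup $G(F)_o$, and that $o\in\Sigma$. Let $K$ be an open normal subgroup of $G(F)_o$ under which $\psi$ is translation invariant.

Put $h(y)=\int_{G(F)_y}\psi f_y$. Our sum is the integral of $h$ over $\Sigma$ with respect to the Euler characteristic with compact supports.

In an apartment through $o$, a closed chamber for the walls through $o$ is a strict fundamental domain for $G(F)_o$. It is a disjoint union of translated vector facets, that is, of simplicial cones $y=o+\sum y_j\omega_j$ with all $y_j>0$. So we must integrate over these cones the function
$$h^\natural(y)=\sum_{y_1\in G(F)_oy\,\cap\,\Sigma}h(y_1).$$

Fix $j$, and put $y'=y-\varepsilon\omega_j$ with $\varepsilon>0$ small. Then $y\le y'$, and $y'$ lies in every convex subcomplex containing $o$ and $y$. Thus $y$ and $y'$ have the same stabilizer in $G(F)_o$. Also, for $g\in G(F)_o$, we have $gy\in\Sigma$ if and only if $gy'\in\Sigma$.

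Let $U$ be the unipotent group given by the roots that are negative on $\omega_j$. The group $U(F)\cap G(F)_y$ maps onto the unipotent radical of the parabolic subgroup of $\bar G_y(\mathbb F_q)$ defined by $y'$. There is an $r\ge0$, depending only on $K$, such that this group lies in $K$ whenever $y_j>r$. For such $y$, averaging over this group gives $h(gy)=h(gy')$ for all $g\in G(F)_o$.

On the range $y_j>r$, the function $h^\natural$ is therefore a left-continuous step function of $y_j$ with bounded support. Half-open intervals have Euler characteristic zero. By Fubini's theorem, only the region where all $y_j\le r$ contributes. That region does not depend on $\Sigma$, so the sum stabilizes. Invariance follows, since $G(F)$ permutes the finite convex subcomplexes.

If $K=G(F)_o^+$ is the pro-unipotent radical, we may take $r=0$. Then only $h(o)$ remains. ∎

For a sheaf $A$ with Weil structure we write $D_A=D_{\chi_A}$.

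### 6.2. Models for representations

Let $\pi$ be a representation of finite length. The characters of the finite groups $\bar G_y(\mathbb F_q)$ on the $G(F)_y^+$-fixed vectors form an element $\chi_\pi\in\mathcal F$. Let $\Theta_\pi$ be the Harish-Chandra character of $\pi$.

**Theorem 6.2.**

*(a) Let $\pi$ be a depth-zero representation of $G(F)$ of finite length. There are character sheaves $A_1,\dots,A_m$ on $\mathcal M$ with Weil structures, and scalars $c_i$, such that*
$$\chi_\pi=\sum c_i\chi_{A_i}\qquad\text{and}\qquad\Theta_\pi=\sum c_iD_{A_i}\ \text{ on }G(F)_0.$$

*(b) Conversely, let $A$ be a character sheaf on $\mathcal M$ with Weil structure. Then $D_A$ is the restriction to $G(F)_0$ of a finite linear combination of irreducible depth-zero characters.*

*Proof.* Let $\psi$ be supported in a compact open subgroup. By [MS, Proposition 4.1], $\Theta_\pi(\psi)$ is the integral of $\psi(g)$ against the alternating sum of the traces of $g$ on the $G(F)_i^+$-fixed vectors. The sum runs over the $g$-stable facets $i$ of any sufficiently large finite convex subcomplex stable under that subgroup. Thus
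$$\Theta_\pi=D_{\chi_\pi}\quad\text{on }G(F)_0.$$
Part (a) now follows from Theorem 5.1.

For (b) it suffices to show that the $\chi_\pi$, with $\pi$ irreducible of depth zero, span $\mathcal F$. Let $\xi$ be a linear form on $\mathcal F$ that kills them all. Write $\xi(f)=\sum_o\int\psi_of_o$, with finitely many functions $\psi_o$ inflated from reductive quotients. Put $\psi=\sum\psi_o$.

For every irreducible $\pi$ we have $\Theta_\pi(\psi)=\xi(\chi_\pi)=0$; in positive depth this holds because $\chi_\pi=0$. By Kazhdan's density theorem [K, Theorem 0], every invariant distribution vanishes on $\psi$. Proposition 6.1 then gives $\xi(f)=D_f(\psi)=0$ for all $f$. ∎

As in [AC], we call $\sum c_iA_i$ a *model* for $\pi$.

## 7. Examples

### 7.1. Supercuspidal packets

Let $G$ be semisimple and simply connected. Choose $w\in N(\mathfrak o)$ such that $w\sigma$ fixes no non-zero vector of $V$. Let $\mathcal L$ be a $w\sigma$-stable Kummer system on $T_k$ with trivial stabilizer in $W$. Normalize the action of $w\sigma$ to be trivial on the stalk at $1$. The characteristic function of $\mathcal L$ is then a character $\theta$.

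For $\lambda\in\Lambda$, the element $\tau_\lambda=\varpi^{-\lambda}w\sigma$ has a unique fixed point $x_\lambda\in V$. It is conjugate to $\sigma$ under $G(\breve F)$: move $x_\lambda$ into the closure of a $\sigma$-stable alcove and apply Lang's theorem.

The Deligne–Lusztig character $(-1)^{\mathrm{rk}_FG}R_T^\theta$ of $\bar G_{x_\lambda}(k)^{\tau_\lambda}$ is irreducible and cuspidal. Compact induction gives an irreducible supercuspidal representation $\pi_\lambda$ of $G(F)$. The isomorphism classes of the $\pi_\lambda$ are indexed by the finite group $\Lambda_w=\Lambda/(1-w\sigma)\Lambda$. They form the L-packet of [DR] and [KV].

Let $\kappa$ be a character of $\Lambda_w$. By Section 4.1, the tame lift of $\mathcal L$ and the holonomy $\kappa$ define a rank one local system on $T_E$. Let $w\sigma$ act on it trivially at the origin. Its $W$-conjugates form a family on the datum $(T,T_E,\{1\})$. This gives a character sheaf $A_{\theta,\kappa}$ on $\mathcal M$ with a Weil structure.

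**Theorem 7.1.** *As distributions on all of $G(F)$,*
$$D_{A_{\theta,\kappa}}=\epsilon\sum_{\lambda\in\Lambda_w}\kappa(\lambda)\,\Theta_{\pi_\lambda},\qquad\epsilon=(-1)^{\dim T-\mathrm{rk}_FG}.$$

*Proof.* Put $B=\mathcal L[\dim T]$ and $e=(V,B)$. Since $\mathcal L$ has trivial stabilizer, every element of $\mathcal W_e^1$ is a scalar multiple of some $a_\lambda=(\tau_\lambda,\varphi)$, where $\varphi$ is the normalized action. The transform (5.1) of $\chi_{A_{\theta,\kappa}}$ is supported on the conjugates of $e$. Its value at $a_\lambda$ is $\kappa(\lambda)$.

The sheaf $\mathrm{ind}\,B$ on $\bar G_{x_\lambda}$ is simple. Its characteristic function is $(-1)^{\dim T}R_T^\theta$; see [L3], and [Sh, Theorem 5.5] for small $q$.

The collection $\chi_{\pi_\mu}$ equals the inducing character on one orbit of vertices and vanishes elsewhere. Its transform is thus also supported on the conjugates of $e$. By Frobenius reciprocity and the orthogonality in (L4), its value at $a_\lambda$ is $\epsilon$ if $\lambda=\mu$ in $\Lambda_w$, and zero otherwise.

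The transform is injective, so $\chi_{A_{\theta,\kappa}}=\epsilon\sum\kappa(\lambda)\chi_{\pi_\lambda}$. This proves the formula on $G(F)_0$. Both sides vanish outside $G(F)_0$. ∎

So the monodromy along the factor $\hat{\mathbb Z}(1)$ of $\pi_1(E)$ records $\theta$, and the monodromy along the factor $\hat{\mathbb Z}$ is the endoscopic element $\kappa$.

### 7.2. SL(2)

Let $G=\mathrm{SL}(2)$, so that $T_E=E$. The data with $H=G$ lie over the four points
$$E[2]=\{\pm1,\ \pm\varpi^{1/2}\}.$$
The regular unipotent class carries one cuspidal local system, so each of these points gives one character sheaf on $\mathcal M$.

Suppose $p$ is odd. The two sheaves at $\pm1$ have nearby cycles concentrated on one orbit of vertices of the tree, and the two at $\pm\varpi^{1/2}$ on the other. These are the four cuspidal coefficient systems $C^\pm$ and $D^\pm$ of [AC]. For $p=2$ all four sheaves are killed by $\mathbf\Psi$.

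Now let $\theta$ be a character of the norm-one group of $\mathbb F_{q^2}$ with $\theta^2\neq1$. Then $\Lambda_w=\mathbb Z/2$ and $\epsilon=1$. Theorem 7.1 gives the following models for the packet $\{\pi_\theta,\pi_\theta'\}$.

| Representation | Model |
|---|---|
| $\pi_\theta\oplus\pi'_\theta$ | $A_{\theta,+}$ |
| $\pi_\theta$ | $\tfrac12(A_{\theta,+}+A_{\theta,-})$ |
| $\pi'_\theta$ | $\tfrac12(A_{\theta,+}-A_{\theta,-})$ |

Both holonomies are needed. In [AC] a single induced coefficient system is given as a model for $\pi_\theta$. But at a vertex of the other orbit its term is a simple Frobenius-stable character sheaf, whose characteristic function cannot vanish by (L4). The required vanishing comes from cancellation between $A_{\theta,+}$ and $A_{\theta,-}$.

## References

[AC] A.-M. Aubert, C. Cunningham, *Character sheaves and depth-zero representations*, arXiv preprint, 2005.

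[AcC] P. Achar, C. Cunningham, *Toward a Mackey formula for compact restriction of character sheaves*, arXiv:1011.1846.

[BG] V. Baranovsky, V. Ginzburg, *Conjugacy classes in loop groups and G-bundles on elliptic curves*, Int. Math. Res. Not. (1996).

[BH] B. Bhatt, D. Hansen, *The six functors for Zariski-constructible sheaves in rigid geometry*, arXiv:2101.09759.

[BKV] R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, *On the depth r Bernstein projector*, Selecta Math. 22 (2016).

[BN] D. Ben-Zvi, D. Nadler, *Elliptic Springer theory*, Compos. Math. 151 (2015).

[BV] R. Bezrukavnikov, Y. Varshavsky, *Affine Springer fibers and depth zero L-packets*, arXiv:2104.13123.

[CuS] C. Cunningham, H. Salmasian, *Character sheaves of algebraic groups defined over non-archimedean local fields*, arXiv:0812.4636.

[DR] S. DeBacker, M. Reeder, *Depth-zero supercuspidal L-packets and their stability*, Ann. of Math. 169 (2009).

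[FGL] D. Frățilă, S. Gunningham, P. Li, *The Jordan–Chevalley decomposition for G-bundles on elliptic curves*, arXiv:2007.03229.

[HHZ] X. He, A. Heleodoro, X. Zhu, *Tame character sheaves and Newton stratification on loop groups*, arXiv:2612.31927.

[HS] D. Hansen, P. Scholze, *Relative perversity*, arXiv:2109.06766.

[Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[I] L. Illusie, *Autour du théorème de monodromie locale*, Astérisque 223 (1994).

[K] D. Kazhdan, *Cuspidal geometry of p-adic groups*, J. Analyse Math. 47 (1986).

[KV] D. Kazhdan, Y. Varshavsky, *Endoscopic decomposition of certain depth zero representations*, Progr. Math. 243 (2006).

[Kö] U. Köpf, *Über eigentliche Familien algebraischer Varietäten über affinoiden Räumen*, Schr. Math. Inst. Univ. Münster (1974).

[Li] P. Li, *Derived categories of character sheaves*, arXiv preprint, 2018.

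[LN] P. Li, D. Nadler, *Uniformization of semistable bundles on elliptic curves*, arXiv:1510.08762.

[L1] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984).

[L2] G. Lusztig, *Character sheaves I–V*, Adv. Math. 56, 57, 59, 61 (1985–86).

[L3] G. Lusztig, *Green functions and character sheaves*, Ann. of Math. 131 (1990).

[L4] G. Lusztig, *On the cleanness of cuspidal character sheaves*, Mosc. Math. J. 12 (2012).

[L5] G. Lusztig, *Unipotent almost characters of simple p-adic groups*, Astérisque 370 (2015).

[Lü] W. Lütkebohmert, *Riemann's existence problem for a p-adic field*, Invent. Math. 111 (1993).

[MS] R. Meyer, M. Solleveld, *Resolutions for representations of reductive p-adic groups via their buildings*, arXiv:0902.4856.

[SGA7] P. Deligne, N. Katz, *Groupes de monodromie en géométrie algébrique II*, Lecture Notes in Math. 340.

[Sh] T. Shoji, *Character sheaves and almost characters of reductive groups II*, Adv. Math. 111 (1995).

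[SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).
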